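\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathcal{T}}
\def\D{\mathcal{D}}
\def\m{\mathsf{m}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Generic simplicity on closed hyperbolic surfaces]{Generic simplicity of Laplace and Aharonov--Bohm eigenvalues on closed hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Laplacian, and the Aharonov--Bohm operators with half-integer circulations, on closed hyperbolic surfaces of any genus. We prove that all their eigenvalues are simple outside a meagre subset of measure zero of Teichm\"uller space. To this end, we follow the eigenbranches as the lengths of a pants decomposition tend to zero along a straight line. A Borel summability argument carries any persistent multiplicity over to imaginary lengths, where the surface is replaced by a family of geodesic triangles, and there it can be ruled out.
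\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$ and let $\T_g$ be its Teichm\"uller space. For a hyperbolic structure $X\in\T_g$ and a closed real $1$-form $A$, we consider the eigenvalue problem
\[
(id+A)^*(id+A)u=\lambda u\quad\text{on }X.
\]
We assume that the circulations of $A$, divided by $2\pi$, are integers or half-integers. Up to a change of gauge, the operator then depends only on the class $\kappa\in H^1(\Sigma;\Z_2)$ that records the loops with half-integer circulation. We denote it by $\Delta_{X,\kappa}$. For $\kappa=0$ it is the nonnegative Laplace--Beltrami operator. For $\kappa\neq0$ it is an Aharonov--Bohm operator, equivalent to the Laplacian on the odd functions of a double cover, see \cite{HHOO}.

We ask whether the spectrum of $\Delta_{X,\kappa}$ is simple for a generic $X$. The following consequence of Kato--Rellich theory will be used throughout.

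\begin{theorem}[{\cite[Chapter VII]{Kato}, \cite[\S14.9]{Buser}}]\label{t:kato}
Along a real-analytic path in $\T_g$, the eigenvalues of $\Delta_{X,\kappa}$, repeated according to multiplicity, are the values of a sequence of real-analytic functions, called eigenbranches.
\end{theorem}

For a generic Riemannian metric the spectrum is simple by a theorem of Uhlenbeck \cite{Uhlenbeck}; see \cite{GK,MS} for recent refinements. These results use perturbations supported in arbitrary open sets. Such perturbations destroy constant curvature, and only $6g-6$ parameters are left. Moreover, the length spectrum of every hyperbolic surface has unbounded multiplicities \cite{Randol}, so a count of parameters is not a safe guide.

For hyperbolic surfaces, the first $2g-2$ eigenvalues are understood when a pants decomposition is short, since they are then governed by a graph \cite{Burger,CC}. Wolpert \cite{Wolpert92} and Judge \cite{Judge02} studied the limits of arbitrary eigenbranches under pinching. A branch may converge to the eigenvalue of a Maass cusp form, and the multiplicities of these are unknown even for the modular group, see \cite{Sarnak}. The same obstacle makes the results of \cite{Wolpert94} on the Phillips--Sarnak conjecture \cite{PS} conditional. Unconditional results in finite-dimensional families were obtained by Hillairet and Judge for polygons and triangles \cite{HJ09,HJ11,HJ18}. To our knowledge, the existence of even one closed hyperbolic surface with simple spectrum has remained open.

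Our main result settles the question in every genus.

\begin{theorem}\label{t:main}
Let $g\geq2$. There is a meagre set $\mathcal N\subset\T_g$ of measure zero such that, for every $X\in\T_g\setminus\mathcal N$ and every $\kappa\in H^1(\Sigma;\Z_2)$, all the eigenvalues of $\Delta_{X,\kappa}$ are simple and different from $\frac14$. In particular, a generic closed hyperbolic surface has simple Laplace spectrum.
\end{theorem}

\begin{corollary}\label{c:zeta}
For $X\in\T_g\setminus\mathcal N$, all the zeros of the Selberg zeta function of $X$ in the half-plane $\operatorname{Re}s>0$ are simple.
\end{corollary}

Theorem \ref{t:main} follows from a ramification result along straight lines. In Section \ref{s:prelim} we fix a pants decomposition, whose cuffs are indexed by a set $E$, together with its twist parameters and a class $\kappa_0\neq0$. Given a direction $a\in(0,\infty)^E$ and $b>0$, we call $X_b$ the surface whose cuffs have lengths $2\pi a_eb$.

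\begin{theorem}\label{t:ray}
For almost every direction $a$ and for $\kappa\in\{0,\kappa_0\}$, no two eigenbranches of $b\mapsto\Delta_{X_b,\kappa}$ coincide identically, and none of them is identically $\frac14$.
\end{theorem}

The scheme of the proof resembles that of Abatangelo and Felli \cite{AF}, who split double Aharonov--Bohm eigenvalues by moving a pole. One replaces the flux by a crack, a device we take from \cite{AF}, and approaches, along a straight line, a configuration with multiple eigenvalues. One then reduces the problem to a finite-dimensional one at the limit eigenvalue, and chooses the direction so that the expansions of the branches differ.

In \cite{AF} the leading terms are enough. Here they are enough at energies up to $\frac14$. At higher energies they involve Fourier coefficients of Maass forms, over which we have no control, so we use the whole expansion in powers of $b^2$. Formally, a geodesic of length $2\pi b$ is a cone point of angle $2\pi\theta$ with $\theta=ib$. We show that the discriminant of the reduced problem is holomorphic in a sector of opening larger than $\pi$ in the variable $\theta$, and is determined there by its expansion. A multiplicity that persists for real lengths therefore gives an exact spectral coincidence for real angles. The latter concerns hyperbolic triangles, and we exclude it by deforming them into spherical triangles with two right angles.

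Some of the ingredients have earlier sources. The truncation of the ends is that of Lax and Phillips and of Colin de Verdi\`ere \cite{CdV}. Cone angles were used as deformation parameters by Judge \cite{Judge95}, and the curvature by Hillairet and Judge \cite{HJ09}. The passage from real to imaginary coupling by Borel summation is modelled on the theory of the Stark effect \cite{GG}. We do not treat surfaces with cusps, and our argument does not identify any individual surface with simple spectrum.

Section \ref{s:prelim} describes the surfaces $X_b$ and two scattering matrices. In Section \ref{s:conv} we prove that every eigenbranch converges as $b\to0$. Section \ref{s:lambda} contains the continuation from lengths to angles, and Section \ref{s:triangles} deals with triangles. Theorem \ref{t:ray} is proved in Section \ref{s:rami}, and its consequences in Section \ref{s:appl}.

\section{Preliminaries}\label{s:prelim}

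\subsection{An equivalent problem with a crack}
Consider the following chain-shaped trivalent graph, with vertices $1,\dots,2g-2$ and edge set $E$. There is a loop at the first and at the last vertex, one edge between $2j-1$ and $2j$, and two edges between $2j$ and $2j+1$. Given two vertices $v\neq v'$, some edge is incident to $v$ and not to $v'$. There are $d=6g-6$ half-edges, and we write $a_h=a_e$ if $h$ is a half-edge of $e$.

Set $b_e=a_eb$. To each vertex we assign the right-angled hyperbolic hexagon whose alternate sides, indexed by the three half-edges at that vertex, have lengths $\pi b_e$. Gluing these sides according to the graph, with matching orientations, gives a surface $Y_b$ with geodesic boundary. Its double is the closed surface $X_b$, of genus $g$.

Let $e_0$ be the loop at the first vertex. The corresponding cuff $\gamma_0$ is nonseparating, and we let $\kappa_0\neq0$ be its dual class. For $\varepsilon=\pm1$, let $\Delta_b^\varepsilon$ be the Laplacian on the functions in $H^1(X_b\setminus\gamma_0)$ whose two traces on $\gamma_0$ differ by the factor $\varepsilon$. Then $\Delta_b^+=\Delta_{X_b,0}$, and $\Delta_b^-$ is gauge equivalent to $\Delta_{X_b,\kappa_0}$. By reflection, the spectrum of $\Delta_b^\varepsilon$ is the union of the Dirichlet and the Neumann spectrum of $Y_b$, with the same condition on the crack. From now on $\varepsilon$ is fixed. We put $\varepsilon_{e_0}=\varepsilon$ and $\varepsilon_e=1$ for $e\neq e_0$.

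\begin{lemma}\label{l:small}
For small $b$, the eigenvalues of $\Delta_b^\varepsilon$ in $[0,\frac14]$ are simple and different from $\frac14$.
\end{lemma}
\begin{proof}
The spectra of $\Delta_b^+$ and $\Delta_b^-$ together form the spectrum of a connected double cover of $X_b$, made of $M=4g-4$ pairs of pants. By the theorem of Otal and Rosas \cite{OR}, this cover has at most $M$ eigenvalues in $[0,\frac14]$. By \cite{Burger}, its first $M$ eigenvalues are $b(c_j+o(1))$. Up to a common positive factor, the $c_j$ are the eigenvalues of the Laplacian of the dual graph with weights $a_e$. That graph is again a chain. Its Laplacian is tridiagonal with nonzero off-diagonal entries, so the $c_j$ are distinct.
\end{proof}

\subsection{Triangles and hexagons as a single family}
Let
\[
\rho_\theta(y)=\frac{\theta^2}{\sinh^2(\theta y)},\qquad \rho_0(y)=\frac1{y^2},
\]
and consider the hyperbolic metric $\rho_\theta(y)(dx^2+dy^2)$ for $0\leq x\leq\pi$. It depends only on $\theta^2$. The \emph{end} $\{y\geq y_0\}$ is a cusp if $\theta=0$, and a sector of angle $\pi\theta$ with vertex at $y=\infty$ if $\theta>0$. If $\theta=ib$, the region $\{y_0\leq y\leq\frac\pi b-y_0\}$ is a \emph{collar} around the geodesic segment $y=\frac\pi{2b}$, of length $\pi b$. In the coordinate $r=\theta\coth(\theta y)$ the metric reads
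\begin{equation}\label{e:rmetric}
\frac{dr^2}{r^2-\theta^2}+(r^2-\theta^2)\,dx^2 .
\end{equation}

Fix $y_0\geq4$ and let $K$ be the ideal triangle with its three cusps $\{y>y_0\}$ removed. We call $K$ the \emph{core}. Its boundary consists of three geodesic sides and three \emph{cuts} $\{y=y_0\}$.

\begin{lemma}\label{l:core}
There are metrics $\m_\tau$ on $K$, depending real-analytically in the $C^2$ norm on $\tau=(\theta_1^2,\theta_2^2,\theta_3^2)$ near $0\in\R^3$, and equal to $\rho_{\theta_j}(y)(dx^2+dy^2)$ near the $j$-th cut, with the following properties.
\begin{enumerate}[\rm(i)]
\item If all $\theta_j\geq0$, attaching the three ends gives the hyperbolic triangle with angles $\pi\theta_j$.
\item If $\theta_j=ib_j$ with $b_j>0$, attaching the regions $\{y_0\leq y\leq\frac{\pi}{2b_j}\}$ gives the right-angled hexagon with alternate sides $\pi b_j$.
\end{enumerate}
The same holds with $r$ in place of $y$ and the cuts at $r=r_0:=1/y_0$.
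\end{lemma}
\begin{proof}
Let $G$ be the symmetric matrix with $G_{jj}=1$ and $G_{kl}=-\cos\pi\theta_j$ for $\{j,k,l\}=\{1,2,3\}$. It is analytic in $\tau$ and has signature $(2,1)$. Realize the hyperbolic plane as a sheet of $\{G^{-1}(\xi,\xi)=-1\}$. The three lines $\{\xi_j=0\}$ have Gram matrix $G$, so they carry the sides of the triangle, or the three remaining sides of the hexagon. The coordinates $(x,y)$ between the lines $k$ and $l$ are given by
\[
\xi_k=\frac{\sin(\theta_jx)}{\sinh(\theta_jy)},\qquad \xi_l=\frac{\sin(\theta_j(\pi-x))}{\sinh(\theta_jy)},\qquad G^{-1}(\xi,\xi)=-1 .
\]
At $\tau=0$ the last equation is $\xi_1\xi_2+\xi_2\xi_3+\xi_1\xi_3=1$, so it determines $\xi_j$ analytically in $(x,y,\tau)$.

Project radially onto the plane $\xi_1+\xi_2+\xi_3=1$, and call $\phi_{j,\tau}(x,y)$ the resulting point. Take cut-off functions $\chi_j$ on $K$, with disjoint supports, equal to $1$ near the $j$-th cut. The map
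\[
\mathrm{id}+\sum_j\chi_j\,(\phi_{j,\tau}\circ\phi_{j,0}^{-1}-\mathrm{id})
\]
preserves the three lines and is close to the identity. Hence it is a diffeomorphism of $K$ onto the truncated polygon, and we let $\m_\tau$ be the pulled-back metric. Since $y$ is an analytic function of $(r,\theta^2)$, the same construction works with $r$.
\end{proof}

\subsection{Some key quantities}
Write $\lambda=s(1-s)$. A function of $y$ alone solves the eigenvalue equation if
\begin{equation}\label{e:zero}
-f''=\lambda\rho_\theta f .
\end{equation}
Let $f_s=y^s(1+O(\theta^2y^2))$ be the Frobenius solution. It is holomorphic in $(s,\theta^2)$ for $s$ near the line $\operatorname{Re}s=\frac12$ and $|\theta y|<\pi$. For $\theta=ib$ we have $f_s(y)=b^{-s}F_s(by)$, where $F_s(\eta)=(\sin\eta)^s\,{}_2F_1(\frac s2,\frac s2;s+\frac12;\sin^2\eta)$ on $(0,\frac\pi2)$. Gauss' connection formula gives
\[
F_s(\tfrac\pi2)=\frac{\sqrt\pi\,\Gamma(s+\frac12)}{\Gamma(\frac{s+1}2)^2},\qquad
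F_s'(\tfrac\pi2)=\frac{2\sqrt\pi\,\Gamma(s+\frac12)}{\Gamma(\frac s2)^2}.
\]
Set $\sigma_+=-F'_{1-s}(\frac\pi2)/F_s'(\frac\pi2)$ and $\sigma_-=-F_{1-s}(\frac\pi2)/F_s(\frac\pi2)$. Then $F_{1-s}+\sigma_+F_s$ is even about $\frac\pi2$ and $F_{1-s}+\sigma_-F_s$ is odd. Moreover $\sigma_+/\sigma_-=\cot^2\frac{\pi s}2$, so that
\begin{equation}\label{e:sigma}
\sigma_\pm(\tfrac12)=-1,\qquad \sigma_+'(\tfrac12)-\sigma_-'(\tfrac12)=2\pi .
\end{equation}

Let $s=\frac12+it$ with $t>0$. Take a solution of \eqref{e:zero} on each collar of $Y_b$, respecting the crack condition, and write it near the cut $h$ as
\begin{equation}\label{e:ab}
\zeta_h=\alpha_hf_s+\beta_hf_{1-s}.
\end{equation}
Splitting it into its even and odd parts, we find that $\alpha,\beta\in\C^d$ satisfy
\begin{equation}\label{e:collar}
\alpha=b^{2s-1}\mathsf C(s)\beta,\qquad
\mathsf C(s)=\bigoplus_{e\in E}\frac{a_e^{2s-1}}2\begin{pmatrix}\sigma_++\sigma_-&\varepsilon_e(\sigma_+-\sigma_-)\\ \varepsilon_e(\sigma_+-\sigma_-)&\sigma_++\sigma_-\end{pmatrix}.
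\end{equation}

The double of the ideal triangle is $\Gamma(2)\backslash\mathbb H$. We recall the facts about this surface that we need, see \cite{Huxley,Iwaniec}. Its cuspidal eigenvalues form a discrete set, which does not contain $\frac14$ (see \cite{Otal}). Its three Eisenstein series $\mathcal E_h(\cdot,s)$ are holomorphic on $\operatorname{Re}s=\frac12$ and satisfy the Neumann condition on the triangle. The constant term of $\mathcal E_h$ in the cusp $h'$ is $\delta_{hh'}y^s+\Phi_{h'h}(s)y^{1-s}$. Since our cusps have width $2\pi$,
\[
\Phi_{hh}=\phi(s)\frac{2^{1-2s}}{2^{2s}-1},\qquad
\Phi_{h'h}=\phi(s)\frac{1-2^{1-2s}}{2^{2s}-1}\quad(h'\neq h),
\]
where $\phi(s)=(2\pi)^{2s-1}\sqrt\pi\,\Gamma(s-\frac12)\zeta(2s-1)/(\Gamma(s)\zeta(2s))$ and $\phi(\frac12)=-1$. For $s=\frac12+it$ with $t>0$, every eigenfunction whose nonzero Fourier modes decay in the cusps is a combination of the $\mathcal E_h$ plus a cusp form.

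We write $\Phi(s)$ for the $d\times d$ direct sum of these matrices over the vertices, and we set
\[
U(s)=\mathsf C(s)\Phi(s).
\]
This matrix is holomorphic and unitary on $\operatorname{Re}s=\frac12$, and $\mathsf C(\frac12)=\Phi(\frac12)=-I$.

\begin{lemma}\label{l:U}
For almost every $a$, the matrix $U'(\frac12)$ has $d$ distinct eigenvalues. For such $a$, so does $U(s)$, for all $s$ on the line $\operatorname{Re}s=\frac12$ outside a discrete set.
\end{lemma}
\begin{proof}
We have $U'(\frac12)=-\mathsf C'(\frac12)-\Phi'(\frac12)=\bigoplus_e(2\log a_e)I_2-N$, with $N$ real symmetric and independent of $a$. By \eqref{e:sigma}, the $2\times2$ diagonal block $N_e$ has off-diagonal entry $\pi$ if $e$ is not a loop, and $\varepsilon_e\pi-2\log2$ if it is. So $N_e$ has two distinct eigenvalues.

When all the differences $|\log a_e-\log a_{e'}|$ tend to infinity, the eigenvalues of $U'(\frac12)$ are those of the blocks $2\log a_e-N_e$, up to $o(1)$. Hence the discriminant of $U'(\frac12)$ is a nonzero polynomial in the $\log a_e$. Where it does not vanish, $U(s)$ has distinct eigenvalues for $s\neq\frac12$ close to $\frac12$, and the last claim follows by analyticity.
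\end{proof}

\section{Convergence of the eigenbranches along a fixed direction}\label{s:conv}

An analytic branch may cross infinitely many others, so even its boundedness needs a proof. Results of this type are due to Wolpert \cite{Wolpert92} and Judge \cite{Judge02}. We give an argument that covers our setting.

\begin{proposition}\label{p:conv}
Every eigenbranch $\lambda(b)$ of $\Delta_b^\varepsilon$ has a finite limit as $b\to0$.
\end{proposition}
\begin{proof}
We use Lemma \ref{l:core} with the coordinate $r$. For small $b$, $Y_b$ is then a fixed surface. It consists of the union $\mathcal K$ of the cores and of the collars $C_e=[0,\pi]\times[-r_0,r_0]$, which carry the metric $dr^2/R+R\,dx^2$ with $R=r^2+b_e^2$.

The function $\lambda(b)$ is a Dirichlet or a Neumann branch, with a real normalized eigenfunction $u$ that is analytic in $b$. On $C_{e_0}$ we remove the crack by multiplying $u$ by $\varepsilon$ on one half. Differentiation in $b$ gives
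\begin{equation}\label{e:HF}
\dot\lambda=2b\sum_ea_e^2\int_{C_e}\Big(u_r^2-\frac{u_x^2}{R^2}\Big)dr\,dx+\mathrm{Err},\qquad
\mathrm{Err}=\int_{\mathcal K}\big(B(\nabla u,\nabla u)-\lambda\eta u^2\big).
\end{equation}
Here $\|B\|_\infty+\|\eta\|_{C^1}\leq Cb$, because the metric of the cores is analytic in $b^2$. By \eqref{e:rmetric}, the relative variation $\eta$ of the area form vanishes near the cuts.

Clearly $|\mathrm{Err}|\leq Cb\lambda$. We also have
\begin{equation}\label{e:err}
|\mathrm{Err}|\leq Cb\,\|\nabla u\|^2_{L^2(\mathcal K)}\quad\text{if }\lambda\geq1 .
\end{equation}
Indeed, testing the equation with a fixed bump function in each core and using the Poincar\'e inequality gives $\|u\|_{L^2(\mathcal K)}\leq C\|\nabla u\|_{L^2(\mathcal K)}$. Then \eqref{e:err} follows from $\lambda\int\eta u^2=\int\nabla u\cdot\nabla(\eta u)$.

On $C_e$, the $n$-th sine or cosine coefficient $f(r)$ of $u$ solves $-(Rf')'+n^2f/R=\lambda f$. Therefore, for every Lipschitz function $\psi$ with compact support,
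\begin{equation}\label{e:agmon}
\int\Big(\frac{n^2}R-\lambda\Big)\psi^2f^2\,dr\leq\int R\,\psi'^2f^2\,dr .
\end{equation}

\smallskip\noindent{\bf Step 1: $\mu=b^2\lambda$ satisfies $\liminf_{b\to0}\mu=0$.}
Suppose not. Then $\lambda\geq1$ for small $b$. Let
\[
J=\|\nabla u\|^2_{L^2(\mathcal K)}+\sum_e\int_{C_e}\Big(Ru_r^2+\frac{r^2u_x^2}{R^2}\Big),\quad\text{so that}\quad
\lambda=J+\sum_e\int_{C_e}\frac{b_e^2u_x^2}{R^2}.
\]
By \eqref{e:HF} and \eqref{e:err}, $\dot\mu\geq bJ>0$ for small $b$. Thus $\mu$ decreases strictly to some $\mu_0>0$ as $b\downarrow0$. We claim that, for small $b$ and every coefficient $f$ with $n\geq1$,
\begin{equation}\label{e:claim}
\int\frac{b_e^2n^2f^2}{R^2}\,dr\leq\frac{C\,J_f}{\sqrt{\mu-\mu_0}},\qquad J_f:=\int\Big(Rf'^2+\frac{r^2n^2f^2}{R^2}\Big)dr .
\end{equation}
For any fixed $c>0$, the part of the left-hand side with $|r|\geq cb_e$ is at most $J_f/c^2$. So it is enough to bound $n^2b_e^{-2}\int_{|r|\leq cb_e}f^2$.

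Assume first that $n^2>a_e^2\mu_0$. There is $c\in(0,\frac12)$, independent of $n$ and of small $b$, such that $n^2/R-\lambda\geq cn^2/b_e^2$ for $|r|\leq2cb_e$. Apply \eqref{e:agmon} with $\psi=1$ for $|r|\leq cb_e$ and $\psi=0$ for $|r|\geq2cb_e$. This gives
\[
\frac{n^2}{b_e^2}\int_{|r|\leq cb_e}f^2\leq C\int_{cb_e\leq|r|\leq2cb_e}f^2\leq CJ_f .
\]

Assume now that $n^2\leq a_e^2\mu_0$, so that $\delta_n:=\lambda b_e^2-n^2\geq a_e^2(\mu-\mu_0)>0$. The function $W=(Rf')^2+(\lambda r^2+\delta_n)f^2$ satisfies $W'=2\lambda rf^2$, so it increases with $|r|$. Since $\lambda b_e^2$ is bounded, for $|r|\leq b_e$ we obtain
\[
(\lambda r^2+\delta_n)f(r)^2\leq W(r)\leq\frac1{b_e}\int_{b_e\leq|r|\leq2b_e}W\leq Cb_eJ_f .
\]
Integrating, $n^2b_e^{-2}\int_{|r|\leq b_e}f^2\leq Cn^2J_f(\lambda b_e^2\delta_n)^{-1/2}$. This proves \eqref{e:claim}.

Summing \eqref{e:claim} over $n$ and $e$ yields $\lambda\leq CJ/\sqrt{\mu-\mu_0}$. Hence $b\dot\mu\geq b^2J\geq c\sqrt{\mu-\mu_0}$. The derivative of $\sqrt{\mu-\mu_0}$ with respect to $\log b$ is then bounded below by a positive constant, which is impossible as $\log b\to-\infty$.

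\smallskip\noindent{\bf Step 2: conclusion.}
Apply \eqref{e:agmon} with $\psi=\chi R^{-1/2}$, where $\chi$ is a fixed cut-off equal to $1$ for $|r|\leq r_0/2$. Then $R\psi'^2\leq C/R$. Summing over $n\geq1$ and using $\int_{C_e}u_x^2/R\leq\lambda$, we get $\int_{C_e}u_x^2/R^2\leq C(1+\lambda)^2$. So \eqref{e:HF} gives $\dot\lambda\geq-2C_1b(1+\lambda)^2$ for some $C_1$.

It follows that $(1+\lambda)^{-1}-C_1b^2$ does not decrease as $b\downarrow0$. By Step 1 it is positive for some arbitrarily small $b$. It is bounded above by $1$, so it has a positive limit.
\end{proof}

\section{Study of the functions \texorpdfstring{$\Lambda_n(\lambda,\theta)$}{Lambda}}\label{s:lambda}

On an end or a collar, the $n$-th Fourier coefficient of an eigenfunction solves
\begin{equation}\label{e:mode}
f''=(n^2-\lambda\rho_\theta)f .
\end{equation}
For $n\geq1$ we now construct a Dirichlet-to-Neumann coefficient which is exact for real $\theta$, and exact up to an exponentially small error for imaginary $\theta$. Let
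\[
S=\{\theta\in\C:\ 0<|\theta|<\theta_0,\ |\arg\theta|<\tfrac{5\pi}8\},
\]
where $\theta_0$ will be reduced whenever necessary.

\begin{lemma}\label{l:Lambda}
Let $\lambda_0\in\R$. If $y_0$ is large and $\theta_0$ is small, there are functions $\Lambda_n(\lambda,\theta)$, $n\geq1$, defined for $|\lambda-\lambda_0|<1$ and $\theta\in S\cup\{0\}$, holomorphic in $\lambda$ and in $\theta\in S$, with the following properties. The constants $C,c>0$ do not depend on $n$.
\begin{enumerate}[\rm(i)]
\item $|\Lambda_n(\lambda,\theta)-n|\leq\frac14$ and $|\Lambda_n(\lambda,\theta)-\Lambda_n(\lambda,0)|\leq C|\theta|^2$.
\item If $\theta\geq0$, then $\Lambda_n=-k_n'(y_0)$, where $k_n$ is the solution of \eqref{e:mode} that decays as $y\to+\infty$ and has $k_n(y_0)=1$.
\item If $\theta$ and $-\theta$ belong to $S$, then $|\Lambda_n(\lambda,\theta)-\Lambda_n(\lambda,-\theta)|\leq Ce^{-c/|\theta|}$.
\item If $\lambda$ is real, $\theta=ib$ with $b>0$, and $f\neq0$ is a solution of \eqref{e:mode} which is even or odd about $y=\frac\pi{2b}$, then $|\Lambda_n(\lambda,ib)+f'(y_0)/f(y_0)|\leq Ce^{-c/b}$.
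\end{enumerate}
\end{lemma}
\begin{proof}
If $-f'/f=n+w$, equation \eqref{e:mode} becomes
\begin{equation}\label{e:riccati}
w'=2nw+w^2+\lambda\rho_\theta .
\end{equation}
For $\omega=e^{\pm i\pi/4}$, let $S_\omega$ be the part of $S$ where $|\arg(\omega\theta)|<\frac{3\pi}8$. These two sectors cover $S$ and overlap around the positive axis. For $\theta\in S_\omega\cup\{0\}$ consider the region
\[
\Pi=\{y_1+\omega\xi:\ y_1\geq y_0,\ |\theta|y_1\leq\tfrac14,\ \xi\geq0\}.
\]
If $y\in\Pi$, the point $p=\theta y$ lies within distance $\frac14$ of the sector $|\arg p|\leq\frac{3\pi}8$. On that set $p/\sinh p$ is bounded and $(p/\sinh p)^2-1=O(|p|^2)$. Hence, on $\Pi$,
\[
|\rho_\theta|\leq C_0y_0^{-2},\qquad|\rho_\theta-\rho_0|\leq C|\theta|^2,
\]
with an absolute constant $C_0$, which we take larger than $\pi^2/4$. Choose $y_0$ so that $(|\lambda_0|+1)C_0y_0^{-2}\leq\frac1{16}$. Then
\[
w\mapsto-\omega\int_0^\infty e^{-2n\omega\xi}\,(w^2+\lambda\rho_\theta)(y+\omega\xi)\,d\xi
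\]
is a contraction, with constant at most $\frac12$, of the set of continuous functions on $\Pi$ that are holomorphic inside and bounded by $\frac14$. Its fixed point $w$ solves \eqref{e:riccati}. We set $\Lambda_n=n+w(y_0)$. The value $w(y_0)$ depends only on the ray from $y_0$, and is a uniform limit of holomorphic functions of $(\lambda,\theta)$. The two bounds on $\rho_\theta$ give (i).

Let $\theta\geq0$. The decaying solution of \eqref{e:mode} is holomorphic in $\operatorname{Re}y>0$ and decays, with its derivative, along both rays. Indeed, it is $e^{-ny}$ times a holomorphic function of $e^{-2\theta y}$ if $\theta>0$, and it is $\sqrt yK_{s-1/2}(ny)$ if $\theta=0$. The solution $\exp(-\int(n+w))$ decays along the ray too, so the Wronskian of the two is zero. This proves (ii). It also shows that the two choices of $\omega$ give the same function for real $\theta$, hence on the whole overlap.

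Now let $w,\tilde w$ be two solutions of \eqref{e:riccati} that are bounded by $\frac14$ on the real interval $[y_0,\frac1{4|\theta|}]$. Since $(w-\tilde w)'=(2n+w+\tilde w)(w-\tilde w)$ and $\operatorname{Re}(2n+w+\tilde w)\geq\frac32$, we have
\begin{equation}\label{e:exp}
|w(y_0)-\tilde w(y_0)|\leq Ce^{-3/(8|\theta|)} .
\end{equation}
As $\rho_\theta=\rho_{-\theta}$, this proves (iii).

In the case (iv), $|\lambda\rho_\theta|\leq\frac1{16}$ on $[y_0,\frac\pi{2b}]$. Put $n_\pm=(n^2\pm\frac1{16})^{1/2}$ and $\xi=\frac\pi{2b}-y$. By Sturm comparison,
\[
n_-\tanh(n_-\xi)\leq-f'/f\leq n_+\coth(n_+\xi).
\]
For $y\leq\frac1{4b}$ we have $\xi\geq1/b$, so that $|f'/f+n|\leq\frac14$ if $b$ is small, uniformly in $n$. Thus \eqref{e:exp} applies again.
\end{proof}

Property (iii) is useful because of the following uniqueness principle.

\begin{lemma}\label{l:quasi}
Let $F$ be bounded and holomorphic on $S$, with $|F(\theta)-F(-\theta)|\leq Ce^{-c/|\theta|}$ whenever $\pm\theta\in S$. If $|F(ib_k)|\leq Ce^{-c/b_k}$ for some sequence $b_k\downarrow0$, then $F\equiv0$.
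\end{lemma}
\begin{proof}
We use two classical results, see \cite[Chapter XI]{HS}. The Ramis--Sibuya theorem concerns bounded holomorphic functions on open sectors that cover a punctured neighbourhood of $0$, whose differences on the overlaps are $O(e^{-c/|\theta|})$. It states that they have a common expansion $\sum c_j\theta^j$, with remainder of order $N$ at most $C^{N+1}N!\,|\theta|^N$ on each proper subsector. Watson's theorem states that a holomorphic function with such an expansion on a sector of opening larger than $\pi$ vanishes if all the $c_j$ do.

Apply the first result to $F(\theta)$ on $S$ and $F(-\theta)$ on $-S$. The decay along $ib_k$ forces $c_j=0$ for all $j$. The second result, on $|\arg\theta|<\frac{9\pi}{16}$, gives $F\equiv0$.
\end{proof}

\section{The spectrum of generic triangles}\label{s:triangles}

Given $\vartheta\in(0,\frac\pi3)^E$, let $T_v$ be the hyperbolic triangle whose angles are the numbers $\vartheta_e$ carried by the three half-edges at $v$. We say that $\vartheta$ is \emph{good} if:
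\begin{enumerate}[\rm(G1)]
\item the Dirichlet spectrum of the disjoint union of the $T_v$ is simple;
\item no Neumann eigenfunction of any $T_v$ vanishes at all three vertices.
\end{enumerate}

\begin{proposition}\label{p:good}
Almost every $\vartheta$ is good. Consequently, for almost every direction $a$ there are arbitrarily small $\theta>0$ such that $\pi\theta a$ is good.
\end{proposition}
\begin{proof}
We first place hyperbolic and spherical triangles in one analytic family. Given angles $\vartheta_1,\vartheta_2,\vartheta_3$, let $G_{jj}=1$ and $G_{kl}=-\cos\vartheta_j$. The adjugate $\widehat G$ of $G$ has entries $\widehat G_{jj}=\sin^2\vartheta_j$ and $\widehat G_{kl}=\cos\vartheta_j+\cos\vartheta_k\cos\vartheta_l$. Suppose that the angles lie in $(0,\frac\pi2]$, or have sum less than $\pi$. Then all entries of $\widehat G$ are nonnegative, and $\widehat G(\xi,\xi)>0$ on the simplex $\{\xi_j\geq0,\ \sum\xi_j=1\}$.

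The restriction of $G$ to the plane $\xi^\perp$ has determinant a positive multiple of $\widehat G(\xi,\xi)$, so it is definite. Since $G$ has at least two positive eigenvalues, it is positive definite. Therefore
\[
\m=\frac{G(\xi\times d\xi,\xi\times d\xi)}{\widehat G(\xi,\xi)^2}
\]
is a Riemannian metric on the closed simplex, analytic in the angles. The identity
\[
\widehat G(\xi,\xi)\widehat G(d\xi,d\xi)-\widehat G(\xi,d\xi)^2=(\det G)\,G(\xi\times d\xi,\xi\times d\xi)
\]
shows that $|\det G|\,\m$ is the metric induced on $\{G^{-1}(\xi,\xi)=\pm1\}$. It is thus the spherical triangle with the given angles if $\det G>0$, and the hyperbolic one if $\det G<0$.

Along a segment of angles, the Dirichlet and Neumann eigenvalues of $\m$ form analytic branches, with eigenfunctions analytic in $H^1$ \cite[Chapter VII]{Kato}. The values of the Neumann eigenfunctions at the vertices are analytic as well. Indeed, by \cite{Groger} the weak Neumann operator $1+\Delta_{\m}$ is an isomorphism from $W^{1,p}$ to $(W^{1,p'})^*$ for some $p>2$. Its inverse is locally analytic in the parameter, and $W^{1,p}\subset C^0$.

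Consider now the spherical triangle with angles $(\frac\pi2,\frac\pi2,\frac\pi\nu)$, where $\nu>2$ is irrational. Separating longitude and colatitude, one finds the eigenvalues $(m\nu+j)(m\nu+j+1)$. For the Dirichlet problem $m\geq1$ and $j$ is odd; for the Neumann problem $m\geq0$ and $j$ is even. Both spectra are simple. A Neumann eigenfunction is the product of $\cos(m\nu\,\cdot)$ in the longitude and of a nontrivial solution of a second order equation in the colatitude. The derivative of this second factor vanishes at the equator, so its value does not. Hence the eigenfunction is nonzero at the two right-angled vertices.

Take a segment in $(0,\frac\pi2]^3$ issuing from this triple. Outside a countable subset of it, both spectra are simple and no Neumann eigenfunction vanishes at the first vertex. The exceptional triples form a countable union of relatively closed sets. By integration in polar coordinates they have measure zero, both among all triples and among those with $\vartheta_1=\vartheta_2$. The second case is the one needed at a loop. This proves (G2), and the simplicity of the Dirichlet spectrum of each $T_v$, for almost every $\vartheta$.

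Finally let $v\neq v'$, and let $e$ be incident to $v$ but not to $v'$. Increase $\vartheta_e$, keeping the other angles fixed, until the angle sum of $T_v$ reaches $\pi$. The area of $T_v$ tends to zero, so all its Dirichlet branches tend to infinity by the Faber--Krahn inequality. None of them is constant, while $T_{v'}$ does not change. Hence the two spectra meet only for countably many $\vartheta_e$. Fubini's theorem gives (G1) almost everywhere, and then also the last assertion.
\end{proof}

\section{Ramification of the eigenbranches}\label{s:rami}

From now on we fix a direction $a$ that satisfies the conclusions of Lemma \ref{l:U} and Proposition \ref{p:good}. We also fix $\lambda_0\geq\frac14$, and we choose $y_0$ as in Lemma \ref{l:Lambda}.

\subsection{Reduction to the cores}
Let $\mathcal H_N$ be the sum over the vertices of the spaces $H^1(K;\C)$, and let $\mathcal H_D$ be the subspace of functions that vanish on the geodesic sides. We denote by $u_{h,n}$ the coefficients of the trace of $u$ on the cut $h$. We use the orthonormal sine basis of $L^2(0,\pi)$ in the Dirichlet problem and the cosine basis in the Neumann problem. On each of the two spaces we define the complex bilinear form
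\[
Q_{\lambda,\theta}(u,\varphi)=\sum_v\int_K(\nabla u\cdot\nabla\varphi-\lambda u\varphi)+\sum_h\sum_{n\geq1}\Lambda_n(\lambda,a_h\theta)\,u_{h,n}\varphi_{h,n}.
\]
The integrals are taken in the metrics of Lemma \ref{l:core} with $\tau_h=a_h^2\theta^2$, continued holomorphically in $\theta^2$.

By Lemma \ref{l:Lambda}, $Q_{\lambda,\theta}$ is bounded, and coercive up to a compact form. It is holomorphic for $\lambda$ near $\lambda_0$ and $\theta\in S$, and tends in norm to $Q_{\lambda,0}$ as $\theta\to0$. Moreover
\begin{equation}\label{e:stokes}
\|Q_{\lambda,\theta}-Q_{\lambda,-\theta}\|\leq Ce^{-c/|\theta|}\quad\text{if }\pm\theta\in S .
\end{equation}
We consider the two problems
\begin{gather}
u\in\mathcal H_D,\qquad Q_{\lambda,\theta}(u,\varphi)=0\quad\text{for all }\varphi\in\mathcal H_D,\tag{$D$}\label{D}\\
u\in\mathcal H_N,\qquad u_{h,0}=\zeta_h(y_0),\qquad Q_{\lambda,\theta}(u,\varphi)=\sum_h\zeta_h'(y_0)\varphi_{h,0}\quad\text{for all }\varphi\in\mathcal H_N,\tag{$N$}\label{N}
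\end{gather}
where each $\zeta_h$ solves \eqref{e:zero} with parameter $a_h\theta$.

Let $\theta\geq0$, and extend the modes $n\geq1$ of $u$ to the ends by means of the functions $k_n$. The solutions of \eqref{D} become the Dirichlet eigenfunctions of the triangles with angles $\pi\theta a_h$. The solutions of \eqref{N} with $\zeta=0$ become their Neumann eigenfunctions with zero mean on every line $\{y=\mathrm{const}\}$ of the ends. Let $\|u\|_*$ be the $L^2$ norm of the extension. Integration by parts in \eqref{e:mode} gives
\begin{equation}\label{e:green}
\operatorname{Im}Q_{\lambda,\theta}(u,\bar u)=-\operatorname{Im}\lambda\,\|u\|_*^2,\qquad
\partial_\lambda Q_{\lambda,\theta}(u,\bar u)=-\|u\|_*^2\quad\text{for real }\lambda .
\end{equation}

For imaginary $\theta$ we recover the surface.

\begin{lemma}\label{l:reduction}
Let $\lambda>\frac14$ be close to $\lambda_0$ and let $b$ be small. There is a form $\mathcal R$ with $\|\mathcal R\|\leq Ce^{-c/b}$ and the following property. Restriction to the cores maps the Dirichlet and Neumann eigenfunctions of $Y_b$ with eigenvalue $\lambda$ injectively to solutions of \eqref{D} and \eqref{N} respectively, with $Q_{\lambda,\theta}$ replaced by $Q_{\lambda,ib}+\mathcal R$. In the Neumann case the coefficients in \eqref{e:ab} satisfy \eqref{e:collar}.
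\end{lemma}
\begin{proof}
On a collar, a mode $n\geq1$ is determined by its values on the two cuts. The corresponding $2\times2$ Dirichlet-to-Neumann matrix is symmetric, and its eigenvalues are the values of $-f'(y_0)/f(y_0)$ for the even and the odd solution. By Lemma \ref{l:Lambda}(iv), it differs from $\Lambda_n(\lambda,ib_e)I_2$ by $O(e^{-c/b})$, uniformly in $n$. Let $\mathcal R$ be the sum of these differences, let $\zeta$ be the mode $n=0$, and apply Green's formula on the cores.
\end{proof}

\subsection{Branches converging to \texorpdfstring{$\frac14$}{1/4}}
Here the first order term separates the branches.

\begin{proposition}\label{p:threshold}
If $b$ and $\lambda-\frac14>0$ are small enough, then $\lambda$ is not a multiple eigenvalue of $\Delta_b^\varepsilon$.
\end{proposition}
\begin{proof}
Take $\lambda_0=\frac14$ and put $\delta=s-\frac12$. There is no cusp form with eigenvalue $\frac14$, so \eqref{D} has only the trivial solution at $(\lambda,\theta)=(\frac14,0)$. The problem is Fredholm of index zero, so the same is true after a small perturbation. By Lemma \ref{l:reduction}, only Neumann eigenfunctions remain to be considered.

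The functions $g_1=\frac12(f_s+f_{1-s})$ and $g_2=(f_s-f_{1-s})/(2\delta)$ form a basis of solutions of \eqref{e:zero}, holomorphic in $(\lambda,\theta^2)$. At $(\frac14,0)$ they equal $\sqrt y$ and $\sqrt y\log y$. Write $\zeta_h=p_hg_1+q_hg_2$, and regard \eqref{N} as an equation of index zero for $(u,p)$, with $q$ given.

At $(\frac14,0)$ the function $\partial_s\mathcal E_h(\cdot,\frac12)$ gives a solution with $q=2\mathbf e_h$ and $p=\Phi'(\frac12)\mathbf e_h$, where $\mathbf e_h$ is the $h$-th coordinate vector. Pair it with a solution that has $q=0$. The symmetry of $Q$ yields $p_h=0$ for that solution and for every $h$, so it is a cusp form and vanishes. Hence the equation for $(u,p)$ is uniquely solvable at $(\frac14,0)$. The same holds for $Q_{\lambda,ib}+\mathcal R$ when $(\lambda,b)$ is close to $(\frac14,0)$, and
\[
p=\big(\tfrac12\Phi'(\tfrac12)+o(1)\big)q\quad\text{as }(\lambda,b)\to(\tfrac14,0).
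\]

Since $p=\alpha+\beta$ and $q=\delta(\alpha-\beta)$, we obtain $\beta=\big(-I+\delta\Phi'(\frac12)+o(\delta)\big)\alpha$. Together with \eqref{e:collar}, this gives
\[
b^{1-2s}\alpha=\Big(I+\delta\big(U'(\tfrac12)+o(1)\big)\Big)\alpha ,
\]
where the matrix does not depend on the eigenfunction. As $\delta\neq0$, this matrix has distinct eigenvalues by Lemma \ref{l:U}. Since $\alpha$ determines the eigenfunction, the eigenspace has dimension at most one.
\end{proof}

\subsection{Analysis of the reduced determinant}
Let now $\lambda_0>\frac14$, and let $s=\frac12+i\sqrt{\lambda-1/4}$ for $\lambda$ near $\lambda_0$. The factor $b^{2s-1}$ in \eqref{e:collar} oscillates as $b\to0$. We replace it by an independent variable $z\in\C$, and substitute
\[
\alpha=z\,\mathsf C(s)\beta
\]
in \eqref{e:ab} and \eqref{N}. Then \eqref{N} takes the form $(\mathcal A_0+z\mathcal A_1)(u,\beta)=0$. The operator $\mathcal A_0(\lambda,\theta)$ is Fredholm of index zero from $\mathcal H_N\times\C^d$ to $\mathcal H_N^*\times\C^d$, and $\mathcal A_1(\lambda,\theta)$ acts on $\beta$ only.

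Fix an operator $\mathcal F$ of finite rank such that $\mathcal B=\mathcal A_0+\mathcal F$ is invertible at $(\lambda_0,0)$, hence nearby. Set
\begin{equation}\label{e:det}
\D_N(\lambda,\theta,z)=\det\big(I+\mathcal B^{-1}(z\mathcal A_1-\mathcal F)\big).
\end{equation}
This is a determinant of fixed finite size and a polynomial of degree at most $d$ in $z$. It vanishes exactly when $\mathcal A_0+z\mathcal A_1$ has a kernel. Define $\D_D(\lambda,\theta)$ in the same way from \eqref{D}, and put $\D=\D_D\D_N$.

Locally uniformly in $z$, the function $\D$ is bounded, holomorphic for $\lambda$ near $\lambda_0$ and $\theta\in S$, and continuous at $\theta=0$. It inherits the estimate \eqref{e:stokes}, because $f_s$ and $f_{1-s}$ depend only on $\theta^2$.

\begin{lemma}\label{l:det}
The following holds for $\lambda$ in a small disc centred at $\lambda_0$.
\begin{enumerate}[\rm(i)]
\item For real $\lambda$ outside a discrete set, $\D(\lambda,0,\cdot)$ has degree $d$ and simple roots.
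\item If $\theta>0$ is small and $\pi\theta a$ is good, there is no $\lambda$ at which $\D(\lambda,\theta,z)=\partial_\lambda\D(\lambda,\theta,z)=0$ for all $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that $\lambda$ is not a cuspidal eigenvalue of $\Gamma(2)$. Then $\D_D(\lambda,0)\neq0$. The solutions of \eqref{N} are the combinations of Eisenstein series, for which $\beta=\Phi(s)\alpha$. So the roots of $\D(\lambda,0,\cdot)$ are precisely the reciprocals of the eigenvalues of $U(s)$. By Lemma \ref{l:U} there are $d$ distinct ones, outside a discrete set of $\lambda$.

(ii) We first show that $\D_N(\lambda,\theta,\cdot)$ is never the zero polynomial. If its constant term vanishes, \eqref{N} has a nontrivial solution with $\alpha=0$. If its coefficient of $z^d$ vanishes, \eqref{N} has a nontrivial solution with $\beta=0$. To see the latter, replace $\beta$ by $\beta/z$, which divides the determinant by $z^d$, and let $z\to\infty$.

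At $(\lambda_0,0)$ we have
\[
\operatorname{Im}\big(f_s'\overline{f_s}\big)(y_0)=\operatorname{Im}s>0,\qquad\operatorname{Im}\big(f_{1-s}'\overline{f_{1-s}}\big)(y_0)=-\operatorname{Im}s<0,
\]
and these signs persist nearby. Take $\varphi=\bar u$ in \eqref{N} and use \eqref{e:green}. The solution with $\alpha=0$ satisfies
\[
\operatorname{Im}\lambda\,\|u\|_*^2=\sum_hc_h|\beta_h|^2\quad\text{with }c_h>0,
\]
so $\operatorname{Im}\lambda\geq0$. The solution with $\beta=0$ gives $\operatorname{Im}\lambda\leq0$ in the same way. If both exist, then $\lambda$ is real and the first solution has $\alpha=\beta=0$. On some triangle it is then a Neumann eigenfunction that vanishes at the three vertices. This contradicts (G2).

Consequently, a point $\lambda$ as in the statement would be a multiple zero of $\D_D(\cdot,\theta)$. By the first identity in \eqref{e:green}, it is real. By the second, $\partial_\lambda Q_{\lambda,\theta}$ is negative definite on the kernel of \eqref{D}, so the order of the zero equals the dimension of that kernel. This contradicts (G1).
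\end{proof}

\subsection{Branches converging to a value above \texorpdfstring{$\frac14$}{1/4}}

\begin{proposition}\label{p:above}
There is no continuous function $\lambda(b)$, tending to $\lambda_0>\frac14$ as $b\to0$, which is a multiple eigenvalue of $\Delta_b^\varepsilon$ for every small $b$.
\end{proposition}
\begin{proof}
Suppose that such a function exists. By Lemma \ref{l:det}(i) there is $z_0$, with $|z_0|=1$, such that $\D(\cdot,0,z_0)\not\equiv0$. Choose a small disc $V$ centred at $\lambda_0$ such that $\D(\cdot,0,z_0)$ has no zero in $\overline V\setminus\{\lambda_0\}$.

For $z$ in a small disc $Z$ centred at $z_0$ and for small $\theta\in S$, let $P(\cdot,\theta,z)$ be the monic polynomial with the same zeros as $\D(\cdot,\theta,z)$ in $V$. Its degree is constant, and the quotient $P/\D$ is uniformly bounded on $V$. Its coefficients are polynomials in the integrals $\oint_{\partial V}\lambda^j\,\partial_\lambda\D/\D\,d\lambda$. Let $F(\theta,z)$ be the resultant of $P$ and $\partial_\lambda P$. It is bounded and holomorphic, and
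\[
|F(\theta,z)-F(-\theta,z)|\leq Ce^{-c/|\theta|}\quad\text{if }\pm\theta\in S .
\]

\smallskip\noindent{\bf Step 1: $F\equiv0$.}
Write $\lambda(b)=\frac14+t(b)^2$ with $t(b)>0$, and fix $z\in Z$ with $|z|=1$. The function $t(b)\log b$ is continuous and tends to $-\infty$. Hence there is a sequence $b_k\downarrow0$ with $b_k^{2it(b_k)}=z$.

Let $\mathcal R_k$ be the form given by Lemma \ref{l:reduction} at $(\lambda(b_k),b_k)$. Replace $\mathcal B$ by $\mathcal B+\mathcal R_k$ in \eqref{e:det} and in its Dirichlet analogue, keeping $\mathcal R_k$ and $z$ fixed as $\lambda$ varies. We obtain a holomorphic function of $\lambda$ which differs from $\D(\lambda,ib_k,z)$ by $O(e^{-c/b_k})$. By Lemma \ref{l:reduction}, the corresponding operator has a kernel of dimension at least two at $\lambda(b_k)$. So this function vanishes there to order at least two.

By the Cauchy estimates, $\D$ and $\partial_\lambda\D$ are $O(e^{-c/b_k})$ at $(\lambda(b_k),ib_k,z)$, and so are $P$ and $\partial_\lambda P$. In particular $P$ has positive degree. The resultant is a combination of $P$ and $\partial_\lambda P$ with bounded coefficients. Therefore $F(ib_k,z)=O(e^{-c/b_k})$, and Lemma \ref{l:quasi} gives $F(\cdot,z)\equiv0$. This holds for $z$ on an arc of the unit circle, hence for all $z\in Z$.

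\smallskip\noindent{\bf Step 2: contradiction for real $\theta$.}
Regard $\D$ as a polynomial of formal degree $d$ in $z$, and let $H(\lambda,\theta)$ be the resultant of $\D$ and $\partial_z\D$. By Lemma \ref{l:det}(i), there is $\lambda_1\in V$ with $H(\lambda_1,0)\neq0$. Fix $\theta>0$ so small that $H(\lambda_1,\theta)\neq0$, and such that $\pi\theta a$ is good.

By Step 1, $P(\cdot,\theta,z)$ has a multiple root for every $z\in Z$. On a smaller disc where the number of distinct roots is maximal, the roots are holomorphic in $z$ and have constant multiplicities. So there is a holomorphic function $\ell(z)$ such that
\[
\D(\ell(z),\theta,z)=\partial_\lambda\D(\ell(z),\theta,z)=0 .
\]
By Lemma \ref{l:det}(ii), $\ell$ is not constant. Differentiating the first identity gives $\partial_z\D(\ell(z),\theta,z)=0$. Thus $H(\cdot,\theta)$ vanishes on the image of $\ell$, which is open, and so on all of $V$. This contradicts $H(\lambda_1,\theta)\neq0$.
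\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ray}]
By Lemma \ref{l:small}, no branch is identically $\frac14$. Suppose that two branches coincide, and let $\lambda(b)$ be their common value. It is a multiple eigenvalue for every $b$, so Lemma \ref{l:small} gives $\lambda(b)>\frac14$ for small $b$. By Proposition \ref{p:conv}, it has a finite limit $\lambda_0\geq\frac14$. Proposition \ref{p:threshold} excludes $\lambda_0=\frac14$, and Proposition \ref{p:above} excludes $\lambda_0>\frac14$.
\end{proof}

\section{Applications to generic surfaces}\label{s:appl}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\mathcal N_\kappa$ be the set of $X\in\T_g$ for which $\Delta_{X,\kappa}$ has a multiple eigenvalue or the eigenvalue $\frac14$. The ordered eigenvalues are continuous on $\T_g$, so $\mathcal N_\kappa$ is a countable union of closed sets.

Let first $\kappa\in\{0,\kappa_0\}$. Two different analytic functions on an interval agree on an at most countable set. Hence Theorem \ref{t:ray} provides a surface $X_*\notin\mathcal N_\kappa$. In Fenchel--Nielsen coordinates, which are real-analytic, $\T_g$ is a convex open subset of $\R^{6g-6}$. Along any segment issuing from $X_*$, the branches of Theorem \ref{t:kato} differ at $X_*$ from each other and from $\frac14$. So the segment meets $\mathcal N_\kappa$ in an at most countable set. Integration in polar coordinates shows that $\mathcal N_\kappa$ has measure zero. It is then also meagre, because a closed set of measure zero is nowhere dense.

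The mapping class group acts on $\T_g$ by diffeomorphisms and permutes the sets $\mathcal N_\kappa$. It acts on $H^1(\Sigma;\Z_2)$ through the full group $\mathrm{Sp}(2g,\Z_2)$, which is transitive on the nonzero classes. Therefore every $\mathcal N_\kappa$ is meagre and has measure zero, and we let $\mathcal N$ be the union of these $2^{2g}$ sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:zeta}]
The zeros of the Selberg zeta function in $\operatorname{Re}s>0$ are the points $s$ such that $s(1-s)$ is a Laplace eigenvalue. The order of such a zero is the multiplicity of the eigenvalue, except at $s=\frac12$, where it is twice the multiplicity (see \cite[Chapter 10]{Iwaniec}). The claim follows from Theorem \ref{t:main} with $\kappa=0$.
\end{proof}

\end{document}
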